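\documentclass[oneside,a4paper,12pt,reqno]{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\newcommand{\one}{\mathbf 1}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Isomorphic sofic covers]{Isomorphic sofic covers for expansive actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every expansive $\mathbb Z^d$-action by automorphisms of a compact
abelian group is shown to be a factor of a sofic shift with the same
entropy, the same invariant measures and the same periodic points.
In particular, sofic covers of equal entropy exist in every
dimension, which Einsiedler and Schmidt left open for~$d\ge2$. The
result holds for any expansive factor of a shift of finite type over
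a group of subexponential growth.
\end{abstract}

\maketitle

Throughout, $G$ is a finitely generated group acting by
homeomorphisms on a compact metric space~$(X,\delta)$. Write~$|g|$
for word length with respect to a finite symmetric generating set,
and~$B_r=\{g\in G\mid |g|\le r\}$. The action is assumed to be
\emph{expansive}: there is a constant~$c>0$ with
\begin{equation}\label{expansive}
\sup_{g\in G}\delta(gx,gx')>2c\quad\text{whenever }x\ne x'.
\end{equation}
For a finite alphabet~$A$, the group acts on~$A^G$
by~$(\gamma z)(g)=z(g\gamma)$. A \emph{subshift} is a closed
invariant subset. It is \emph{of finite type} if it is defined by
finitely many local rules, and \emph{sofic} if it is a factor of a
shift of finite type. A \emph{cover} of~$X$ is a continuous
equivariant surjection~$\pi:Y\to X$ from a subshift.

Call a cover \emph{isomorphic} if the set~$X_1\subset X$ of points
with exactly one preimage has full measure for \emph{every} invariant
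probability measure on~$X$. The set~$X_1$ is an invariant~$G_\delta$
on which~$\pi^{-1}$ is continuous. So an isomorphic cover induces a
bijection between the invariant measures of~$Y$ and those of~$X$, and
corresponding measures give isomorphic systems. If~$G$ is amenable,
then the variational principle shows that
\begin{equation}\label{entropy}
h_{\rm top}(Y)=h_{\rm top}(X).
\end{equation}
A finite orbit carries an invariant measure, and therefore lies
in~$X_1$. Hence, for every subgroup~$L$ of finite index,~$\pi$
restricts to a bijection
\begin{equation}\label{periodic}
\Fix_Y(L)\longrightarrow\Fix_X(L)
\end{equation}
between the sets of points fixed by~$L$.

\begin{example}
For~$G=\mathbb Z$, the Markov partitions of Sinai~\cite{sinai} and
Bowen~\cite{bowen} provide hyperbolic systems with covers of finite
type satisfying~\eqref{entropy}. Fried~\cite{fried} extended this
theory to all expansive factors of shifts of finite type. Such covers
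are usually not isomorphic, because the boundary of the partition
carries invariant measures. The resulting error in the count of
periodic points is corrected by the alternating sum of
Manning~\cite{manning}. Symbolic models which preserve all invariant
measures are studied by Burguet~\cite{burguet}, but there they are
not required to be sofic.
\end{example}

\begin{example}\label{problem}
Let~$G=\mathbb Z^d$ act by automorphisms of a compact abelian group.
For~$d\ge2$ the space~$X$ is often infinite-dimensional, with no
single element of~$G$ acting expansively. Einsiedler and
Schmidt~\cite{es} used homoclinic points to build covers
satisfying~\eqref{entropy} for a general class of expansive actions
with completely positive entropy. Adapting work of Kenyon and
Vershik~\cite{kv}, they showed that these covers are sofic
when~$d=1$. For~$d\ge2$ they obtained sofic covers only in special
cases, and the existence of a sofic cover of equal entropy was left
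open in general. A further family of explicit covers, given by
dissipative sandpiles, appears in work of Schmidt and
Verbitskiy~\cite{sv}.
\end{example}

The purpose of this paper is to solve the problem in
Example~\ref{problem}, for every~$d$ and with no hypothesis on the
entropy. The covers found are not those of~\cite{es}. They are
isomorphic as well as sofic, and their construction uses no algebraic
structure on~$X$.

\section{Groups of subexponential growth}

The group~$G$ has \emph{subexponential growth}
if~$|B_r|^{1/r}\to1$. Such groups are amenable, and they include all
finitely generated nilpotent groups.

The construction may be outlined as follows. By expansiveness, one
bit of information about each of a collection of functions along a
large piece of an orbit determines the values at the centre with high
accuracy. Each bit is obtained by comparing an approximate value with
a threshold. The accuracy gained is exponential in the radius, so
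there is room to use a different threshold for every purpose for
which a value is read. A value is then in doubt for at most one
purpose. Consequently the doubts about different symbols of the code
spread along disjoint trees, and an invariant measure forces these
trees to be finite.

Three known ideas are used. The exponential gain comes from a metric
built with Frink's lemma~\cite{frink}, as was done by
Fathi~\cite{fathi} for~$\mathbb Z$ and by Meyerovitch and
Tsukamoto~\cite{mt} for~$\mathbb Z^d$. Staggered families of cuts are
a standard device in dimension theory (see Ostrand~\cite{ostrand}).
The last step is an instance of the mass transport
principle~\cite{blps}.

\begin{theorem}\label{main}
If~$G$ has subexponential growth, then every expansive action of~$G$
has an isomorphic cover~$\pi:Y\to X$ with the following properties.
\begin{enumerate}
\item[(a)] If~$X$ is a factor of a shift of finite type, then~$Y$ is
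sofic.
\item[(b)] There are constants~$C$ and~$r$ such that, for
any~$x\in X$ and any finite set~$F\subset G$, the points
of~$\pi^{-1}(x)$ agree at all but at most~$C\,|B_rF\setminus F|$ of
the sites in~$F$.
\item[(c)] The map~$\pi$ has an equivariant Borel right inverse,
defined on all of~$X$.
\end{enumerate}
\end{theorem}

The hypothesis in~(a) is clearly necessary for the existence of any
sofic cover.

\begin{proof}
We begin by choosing the functions to be read. Say that~$x$ and~$x'$
are \emph{close at}~$w\in G$, with respect to a
family~$(\phi_i)_{i\in I}$ of non-negative functions on~$X$, if there
is some~$j\in I$ with~$\phi_j(wx)>0$ and~$\phi_j(wx')>0$.

\begin{lemma}\label{functions}
There are~$\alpha>1$ and a finite family of continuous
functions~$\phi_i:X\to[0,1]$, $i\in I$, with~$\max_i\phi_i(x)=1$ for
all~$x$, such that the following hold. If~$x,x'$ are close at
every~$w\in B_r$, then
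\begin{equation}\label{gain}
|\phi_i(x)-\phi_i(x')|\le16\alpha^{-r}\quad\text{for all }i\in I.
\end{equation}
If~$x,x'$ are close at every~$w\in G$, then~$x=x'$.
\end{lemma}

\begin{proof}
By~\eqref{expansive} and compactness, there is some~$\ell\ge1$ such
that~$\delta(x,x')\le c$ whenever~$\delta(gx,gx')\le2c$ for
all~$g\in B_\ell$. Put
\[
n(x,x')=\min\{|g|\mid\delta(gx,gx')>c\},
\]
with~$n(x,x)=\infty$. If~$m=\min\{n(x,x'),n(x',x'')\}$,
then~$\delta(gx,gx'')\le2c$ for~$|g|<m$, and
so~$\delta(gx,gx'')\le c$ for~$|g|<m-\ell$.
Thus~$n(x,x'')\ge m-\ell$. Taking~$\alpha=2^{1/\ell}$
and~$\rho=\alpha^{-n}$, we get
\[
\rho(x,x'')\le2\max\{\rho(x,x'),\rho(x',x'')\}.
\]
Frink's lemma~\cite{frink} states that for any symmetric non-negative
function~$\rho$ which satisfies this inequality and vanishes exactly
on the diagonal, there is a metric~$D$ with~$D\le\rho\le4D$.
Since~$n(x,x')\to\infty$ as~$\delta(x,x')\to0$, the identity
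map~$(X,\delta)\to(X,D)$ is continuous, and hence is a homeomorphism.

Cover~$X$ by finitely many~$D$-balls of radius~$\frac1{16}$, with
centres~$p_i$ for~$i\in I$, and let
\[
\phi_i(x)=\min\bigl\{1,\max\{0,2-16D(x,p_i)\}\bigr\}.
\]
Then~$\max_i\phi_i=1$. If~$x,x'$ are close at~$w$,
then~$D(wx,wx')<\frac14$, so~$\rho(wx,wx')<1$
and~$\delta(wx,wx')\le c$. If this holds for all~$w\in G$,
then~$x=x'$. If it holds for all~$w\in B_r$, then~$n(x,x')>r$,
so~$D(x,x')\le\alpha^{-r}$ and~\eqref{gain} follows.
\end{proof}

By the growth hypothesis we may fix~$r$ so large
that~$\eta=16\alpha^{-r}$ satisfies
\begin{equation}\label{room}
18\,\eta\,|I|\,|B_r|<1.
\end{equation}
In particular~$3\eta<\frac13$. By~\eqref{room} we may
choose~$|I||B_r|+1$ \emph{thresholds}
\[
\tau_*\quad\text{and}\quad\tau_{w,i}\quad(w\in B_r,\ i\in I)
\]
in the interval~$[\frac13,\frac23]$, any two of which differ by more
than~$6\eta$.

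The elements of~$\mathcal N=G\times I$ will be called \emph{nodes}. A
point~$x\in X$ defines a function on nodes by
\[
t_x(g,i)=\phi_i(gx).
\]
An \emph{approximation} to~$x$ is a
function~$a:\mathcal N\to\mathbb R$
with~$\Vert a-t_x\Vert_\infty\le\eta$.

Say that an array~$b\in\{0,1\}^{B_r\times I}$ \emph{describes} a
point~$x$ if, for each~$w\in B_r$, there is at least one~$j$
with~$b(w,j)=1$, and every such~$j$ has~$\phi_j(wx)>0$. Two points
described by the same array are close at every~$w\in B_r$. For
each~$b$ fix a point~$p(b)\in X$, choosing one described by~$b$ if
there is any. For~$a:\mathcal N\to\mathbb R$ define
\begin{equation}\label{rule}
(Ra)(g,i)=\phi_i(p(b)),\quad\text{where }
b(w,j)=\one\bigl[a(wg,j)>\tau_{w,i}\bigr].
\end{equation}
This is a local rule, it commutes with the shift, and it takes only
finitely many values. If~$\Vert a-t_x\Vert_\infty<\frac13$, then the
array in~\eqref{rule} describes~$gx$, because the thresholds lie
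in~$[\frac13,\frac23]$ and~$\max_j\phi_j=1$. So, by~\eqref{gain},
\begin{equation}\label{contract}
\Vert a-t_x\Vert_\infty\le3\eta\quad\Longrightarrow\quad
\Vert Ra-t_x\Vert_\infty\le\eta.
\end{equation}

For~$x\in X$ and~$\epsilon\in\{\eta,3\eta\}$, define a directed
graph~$\mathcal G(x,\epsilon)$ on~$\mathcal N$ by drawing an arrow
\[
(wg,j)\longrightarrow(g,i)\quad\text{whenever }w\in B_r\text{ and }
|t_x(wg,j)-\tau_{w,i}|\le\epsilon.
\]
In this case we call~$(wg,j)$ a \emph{child} of~$(g,i)$. A node~$u$
is a \emph{root} if~$|t_x(u)-\tau_*|\le\epsilon$. No number lies
within~$3\eta$ of two thresholds, so
\begin{equation}\label{functional}
\text{at most one arrow leaves any node, and none leaves a root.}
\end{equation}
The \emph{tree} of a root is the set of nodes whose forward path ends
at that root, and the \emph{height} of such a node is the length of
the path. By~\eqref{functional}, distinct roots have disjoint trees,
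and a child of a node of height~$k$ has height~$k+1$. The graph may
contain cycles, but they meet no tree. Write~$T(x,\epsilon)$ for the
union of the trees. Every root and arrow of~$\mathcal G(x,\eta)$ is
one of~$\mathcal G(x,3\eta)$, so~$T(x,\eta)\subset T(x,3\eta)$.

If~$|t_x(v)-\tau|>\eta$, then all approximations to~$x$ lie on the
same side of~$\tau$ at the node~$v$. Hence, for
approximations~$a,a'$ to~$x$ and any node~$u$,
\begin{equation}\label{children}
\begin{gathered}
(Ra)(u)=(Ra')(u)\\
\text{if $a$ and $a'$ agree on the children of $u$ in }
\mathcal G(x,\eta).
\end{gathered}
\end{equation}

Now choose a cover~$q:Z\to X$, with~$Z$ of finite type if that is
possible. Some cover always exists. Indeed, one may take the set
of~$z\in I^G$ for which there is a point~$x$
with~$\phi_{z(g)}(gx)=1$ for all~$g$. This point is unique by
Lemma~\ref{functions}, and the map~$z\mapsto x$ is onto and has
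compact graph.

Choose locally constant functions~$\psi_i$ on~$Z$
with~$|\psi_i-\phi_i\circ q|\le\eta$, and
write~$a_z(g,i)=\psi_i(gz)$. Thus~$a_z$ is an approximation
to~$q(z)$. Let~$V\subset\mathbb R$ be the finite set of all values
taken by the~$\psi_i$ and by the rule~\eqref{rule}. Define~$\Omega$
to be the set of triples~$(z,a,M)$, with~$z\in Z$,
$a\in V^{\mathcal N}$ and~$M\subset\mathcal N$, that satisfy the
following rules.
\begin{enumerate}
\item[(R1)] $\Vert a-a_z\Vert_\infty\le2\eta$.
\item[(R2)] $a=Ra$ on~$M$, and~$a=a_z$ off~$M$.
\item[(R3)] If~$|a(u)-\tau_*|\le2\eta$, then~$u\in M$.
\item[(R4)] If~$(g,i)\in M$, $w\in B_r$
and~$|a(wg,j)-\tau_{w,i}|\le2\eta$, then~$(wg,j)\in M$.
\end{enumerate}
We say that such a triple lies \emph{over}~$q(z)$. The rules are
local and shift-invariant, so~$\Omega$ is a subshift, and it is of
finite type if~$Z$ is.

\begin{lemma}\label{sound}
If~$(z,a,M)\in\Omega$ lies over~$x$, then~$a$ is an approximation
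to~$x$, and~$a=Ra$ on~$T(x,\eta)$.
\end{lemma}

\begin{proof}
By~(R1) we have~$\Vert a-t_x\Vert_\infty\le3\eta$, so~$Ra$ is an
approximation to~$x$ by~\eqref{contract}. By~(R2), so is~$a$.
Therefore, at any node where~$t_x$ is within~$\eta$ of a
threshold,~$a$ is within~$2\eta$ of it. Rule~(R3) now shows that~$M$
contains the roots of~$\mathcal G(x,\eta)$, and~(R4) shows that it
contains all the children in~$\mathcal G(x,\eta)$ of its own
elements. Hence~$T(x,\eta)\subset M$, and~(R2) completes the proof.
\end{proof}

\begin{lemma}\label{complete}
Let~$z\in Z$ and~$x=q(z)$, and let~$T$ be either~$\emptyset$
or~$T(x,\eta)$. If~$a'\in V^{\mathcal N}$ is an approximation to~$x$
with~$a'=Ra'$ on~$T$, then there is a triple~$(z,a,M)\in\Omega$
with~$a=a'$ on~$T$. In particular, some point of~$\Omega$ lies over
each point of~$X$.
\end{lemma}

\begin{proof}
Take~$M=T(x,3\eta)$, and measure heights in~$\mathcal G(x,3\eta)$.
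Fix~$k\ge0$. Start with the function equal to~$a'$ on~$T$ and
to~$a_z$ elsewhere. For~$m=k,k-1,\dots,0$ in turn, apply~$R$ to the
current function, and use the result to overwrite the values at the
nodes of~$M\setminus T$ of height~$m$. By~\eqref{contract}, every
function arising in this way is an approximation to~$x$. Call the
last one~$a_k$.

The children in~$\mathcal G(x,\eta)$ of a node of height~$m$ have
height~$m+1$, so their values do not change at or after stage~$m$.
By~\eqref{children}, it follows that~$a_k=Ra_k$ at the nodes
of~$M\setminus T$ of height at most~$k$. The same equation holds
on~$T$, since the children in~$\mathcal G(x,\eta)$ of a node in~$T$
lie in~$T$, where~$a_k=a'$.

Let~$a$ be a limit point of~$(a_k)$ in~$V^{\mathcal N}$. It is an
approximation to~$x$ and it equals~$a'$ on~$T$. It satisfies~(R2)
because~$R$ is local, and it satisfies~(R1) because~$a_z$ is also an
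approximation to~$x$. At any node where~$a$ is within~$2\eta$ of a
threshold,~$t_x$ is within~$3\eta$ of it. So~(R3) and~(R4) follow
from the choice of~$M$. For the last statement,
take~$T=\emptyset$ and~$a'=a_z$.
\end{proof}

The cover is obtained by reading each value against the one threshold
not used in~\eqref{rule}. Define~$\kappa:\Omega\to\{0,1\}^{\mathcal N}$
by
\[
\kappa(z,a,M)(u)=\one\bigl[a(u)>\tau_*\bigr],
\]
and let~$Y=\kappa(\Omega)$. This is a subshift with
alphabet~$\{0,1\}^I$. It is sofic if~$Z$ is of finite type, as
required for~(a).

Suppose that~$y\in Y$ is the image of a triple lying over~$x$. By
Lemma~\ref{sound}, for each~$g$ there is at least one~$j$
with~$y(g,j)=1$, and every such~$j$ has~$\phi_j(gx)>0$. By
Lemma~\ref{functions}, this determines~$x$. So there is a well-defined
equivariant map~$\pi:Y\to X$ with~$\pi(\kappa(z,a,M))=q(z)$. It is
continuous because~$\kappa$ is a quotient map, and it is onto by
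Lemma~\ref{complete}.

\begin{lemma}\label{fibres}
If two points of~$\pi^{-1}(x)$ differ at a node~$u$, then~$u$ is a
root of~$\mathcal G(x,\eta)$ and its tree is infinite.
\end{lemma}

\begin{proof}
Let the two points come from triples~$(z,a,M)$ and~$(z',a',M')$. Both
lie over~$x$, so~$a$ and~$a'$ are approximations to~$x$. They compare
differently with~$\tau_*$ at~$u$, so~$u$ is a root
and~$a(u)\ne a'(u)$. On the tree of~$u$ we have~$a=Ra$ and~$a'=Ra'$
by Lemma~\ref{sound}. By~\eqref{children}, any node of this tree at
which~$a$ and~$a'$ differ has a child at which they differ. Thus the
tree has nodes of every height.
\end{proof}

We can now show that the cover is isomorphic. Let~$\mu$ be an
invariant probability measure on~$X$. For nodes~$v$ and~$u$,
let~$E(v,u)$ be the set of~$x$ for which~$u$ is a root
of~$\mathcal G(x,\eta)$ and~$v$ lies in its tree. This is a countable
union of closed sets. Since~$t_{\gamma x}(g,i)=t_x(g\gamma,i)$,
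invariance gives
\[
\mu\bigl(E((g,j),(e,i))\bigr)=\mu\bigl(E((e,j),(g^{-1},i))\bigr),
\]
where~$e$ is the identity of~$G$. For fixed~$v$ the sets~$E(v,u)$ are
pairwise disjoint, by~\eqref{functional}. Therefore
\begin{equation}\label{transport}
\sum_{i\in I}\sum_{v\in\mathcal N}\mu\bigl(E(v,(e,i))\bigr)
=\sum_{j\in I}\sum_{u\in\mathcal N}\mu\bigl(E((e,j),u)\bigr)\le|I|.
\end{equation}
The left-hand side is the expected total size of the trees rooted
in~$\{e\}\times I$, so these trees are finite almost surely. As~$\mu$
is invariant and~$G$ is countable, for~$\mu$-almost every~$x$ all the
trees of~$\mathcal G(x,\eta)$ are finite. By Lemma~\ref{fibres}, any
such~$x$ has exactly one preimage.

For~(b), an infinite tree with its root in~$F\times I$ contains a
node outside~$F\times I$ which is the child of a node inside. That
child lies in~$(B_rF\setminus F)\times I$. The trees are disjoint, so
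at most~$|I||B_rF\setminus F|$ infinite trees are rooted
in~$F\times I$. Lemma~\ref{fibres} gives~(b) with~$C=|I|$.

For~(c), define~$s:X\to\{0,1\}^{\mathcal N}$ by
\[
s(x)(u)=\min\{y(u)\mid y\in\pi^{-1}(x)\}.
\]
This map is equivariant. It is Borel, since the set
where~$s(x)(u)=0$ is the image under~$\pi$ of a compact set. It
remains to check that~$s(x)\in\pi^{-1}(x)$. For each root~$u$
of~$\mathcal G(x,\eta)$, choose a triple~$(z^u,a^u,M^u)$ over~$x$
whose image under~$\kappa$ attains the minimum at~$u$.
Fix~$z\in q^{-1}(x)$. Let~$a'$ equal~$a^u$ on the tree of~$u$ for
each~$u$, and equal~$a_z$ off~$T(x,\eta)$. By Lemma~\ref{sound}
and~\eqref{children}, $a'$ is an approximation to~$x$ with~$a'=Ra'$
on~$T(x,\eta)$. Lemma~\ref{complete} then gives a point
of~$\pi^{-1}(x)$ which agrees with~$s(x)$ at every root. By
Lemma~\ref{fibres} it agrees with~$s(x)$ at all other nodes too.
\end{proof}

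\section{Examples}

The first two examples verify the hypothesis of
Theorem~\ref{main}(a) in the main cases of interest, and the first
completes the solution of the problem in Example~\ref{problem}. The
third is a topological consequence. The last shows that two natural
strengthenings of the theorem are false.

\begin{example}\label{algebraic}
Let~$\mathbb Z^d$ act expansively by automorphisms of a compact
abelian group~$X$. By Schmidt~\cite{schmidt90},
\cite[Ch.~II]{schmidt}, the dual group is a finitely generated module
over~$\Lambda=\mathbb Z[u_1^{\pm1},\dots,u_d^{\pm1}]$, and the
variety of its annihilator misses the unit
torus~$\mathbb S^d\subset(\mathbb C^*)^d$. If~$f_1,\dots,f_k$
generate the annihilator, then
\[
f(u)=\sum_{j=1}^{k}f_j(u)f_j(u^{-1})
\]
lies in the annihilator and is positive on~$\mathbb S^d$. By Wiener's
lemma it has an inverse~$f^{-1}\in\ell^1(\mathbb Z^d)$. A finite
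presentation of the dual module gives an~$m\times n$ matrix~$P$
over~$\Lambda$ with
\[
X=\{x\in(\mathbb R^n/\mathbb Z^n)^{\mathbb Z^d}\mid Px=0\},
\]
where the variables~$u_i$ act as shifts. Moreover~$fx=0$ for
all~$x\in X$.

Let~$K$ be the sum of the absolute values of all the coefficients
of~$f$ and of~$P$. The set
\[
Z=\{(v,v')\in(\mathbb Z^n\times\mathbb Z^m)^{\mathbb Z^d}\mid
\Vert v\Vert_\infty,\Vert v'\Vert_\infty\le K,\ Pv=fv'\}
\]
is a shift of finite type. The homoclinic
map~$q(v,v')=f^{-1}v\bmod1$, of the kind used in~\cite{es}, is
continuous and equivariant. It takes values in~$X$
because~$Pf^{-1}v=v'$. To see that it is onto, lift~$x\in X$ to a
point~$\tilde x$ with coordinates in~$[0,1)$.
Then~$(f\tilde x,P\tilde x)$ lies in~$Z$ and is sent to~$x$.

By Theorem~\ref{main}, \emph{every expansive~$\mathbb Z^d$-action by
automorphisms of a compact abelian group has an isomorphic sofic
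cover}. This cover has the same entropy by~\eqref{entropy}, and
by~\eqref{periodic} it has the same zeta function in the sense of
Lind~\cite{lind}.

For instance, let~$f\in\Lambda$ be any polynomial with no zeros
on~$\mathbb S^d$, and take the action dual to~$\Lambda/f\Lambda$. The
formul{\ae} of Lind, Schmidt and Ward~\cite{lsw} show that there is a
sofic~$\mathbb Z^d$-shift~$Y$ with
\[
h_{\rm top}(Y)=\int_{\mathbb S^d}\log|f|
\qquad\text{and}\qquad
|\Fix_Y(L)|=\prod_{\zeta\in L^\perp}|f(\zeta)|
\]
for every subgroup~$L$ of finite index. Here the integral is taken
against normalized Haar measure, and~$L^\perp\subset\mathbb S^d$ is
the annihilator of~$L$.
\end{example}

\begin{example}
Suppose that~$G$ has subexponential growth and that the expansive
action has the shadowing property. Thus there is some~$\epsilon>0$
with the following property: if a family~$(z_g)_{g\in G}$ in~$X$
has~$\delta(sz_g,z_{sg})<\epsilon$ for all~$g\in G$ and~$s\in B_1$,
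then some~$x$ has~$\delta(gx,z_g)\le c$ for all~$g$. The families of
this kind with values in a fixed finite subset of~$X$ form a shift of
finite type. The point~$x$ is unique by~\eqref{expansive}, and so
depends continuously on the family. If the finite subset is dense
enough, then every~$x$ arises. Hence the action has an isomorphic
sofic cover. For~$G=\mathbb Z$ this applies to Anosov diffeomorphisms
and to basic sets of Axiom~A diffeomorphisms, and in that case
Theorem~\ref{main}(b) shows that the cover is also bounded-to-one.
\end{example}

\begin{example}
An action has the \emph{small boundary property} if~$X$ has a basis
of open sets whose boundaries are null for every invariant
probability measure. For expansive homeomorphisms this follows from
work of Ma\~n\'e~\cite{mane} and Lindenstrauss~\cite{lindenstrauss}.
Gutman, Lindenstrauss and Tsukamoto~\cite{glt} proved it
for~$\mathbb Z^d$-actions of mean dimension zero with the marker
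property, a hypothesis which excludes periodic points.

Theorem~\ref{main} gives the property for all expansive actions of
groups of subexponential growth. Let~$U$ be an open neighbourhood of
a point~$x$, and choose a clopen set~$Q\subset Y$
with~$\pi^{-1}(x)\subset Q\subset\pi^{-1}(U)$. The open
set~$O=X\setminus\pi(Y\setminus Q)$ contains~$x$, and it lies in the
closed set~$\pi(Q)\subset U$. Its boundary is contained
in~$\pi(Q)\cap\pi(Y\setminus Q)$, which consists of points with more
than one preimage.
\end{example}

\begin{example}
The cover in Theorem~\ref{main}(a) cannot in general be of finite
type. Let the first generator of~$\mathbb Z^d$ act
on~$\mathbb R^2/\mathbb Z^2$ by the
matrix~$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$,
with eigenvalues~$\lambda^{\pm1}$, and let the others act trivially.
For~$L_n=n\mathbb Z\times\mathbb Z^{d-1}$ we have
\[
|\Fix_X(L_n)|=\lambda^n+\lambda^{-n}-2.
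\]
If~$Y$ is of finite type, then its points fixed by the last~$d-1$
generators form a~$\mathbb Z$-shift of finite type,
so~$|\Fix_Y(L_n)|=\tr H^n$ for some matrix~$H$.
Then~\eqref{periodic} would require~$1$ to be an eigenvalue of~$H$
with multiplicity~$-2$.

Nor can the cover in general be bounded-to-one when~$d\ge2$. For the
expansive~$\mathbb Z^2$-action dual to~$\Lambda/(3+u_1+u_2)\Lambda$,
the dual group has infinite rank, so~$X$ has infinite topological
dimension. By a theorem of Hurewicz~\cite{engelking}, a compact
metric space which is an at most~$k$-to-one continuous image of a
zero-dimensional compact metric space has dimension less than~$k$.
\end{example}

Two questions are not decided here. The first is whether there is
always a cover of finite type if only~\eqref{entropy} is required.
The shift~$\Omega$ does not serve, since it retains all the
redundancy of~$Z$. The second is whether the growth hypothesis, which
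enters the construction only through~\eqref{room}, can be removed.

\begin{thebibliography}{99}

\bibitem{blps}
I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm, `Group-invariant
percolation on graphs', \emph{Geom. Funct. Anal.} \textbf{9} (1999),
29--66.

\bibitem{bowen}
R.~Bowen, `Markov partitions for Axiom~A diffeomorphisms',
\emph{Amer. J. Math.} \textbf{92} (1970), 725--747.

\bibitem{burguet}
D.~Burguet, `Embedding asymptotically expansive systems',
\emph{Monatsh. Math.} \textbf{184} (2017), 21--49.

\bibitem{es}
M.~Einsiedler and K.~Schmidt, `Markov partitions and homoclinic
points of algebraic $\mathbb Z^d$-actions', \emph{Proc. Steklov Inst.
Math.} \textbf{216} (1997), 259--279.

\bibitem{engelking}
R.~Engelking, \emph{Dimension theory} (North-Holland, Amsterdam,
1978).

\bibitem{fathi}
A.~Fathi, `Expansiveness, hyperbolicity and Hausdorff dimension',
\emph{Comm. Math. Phys.} \textbf{126} (1989), 249--262.

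\bibitem{fried}
D.~Fried, `Finitely presented dynamical systems', \emph{Ergodic
Theory Dynam. Systems} \textbf{7} (1987), 489--507.

\bibitem{frink}
A.~H. Frink, `Distance functions and the metrization problem',
\emph{Bull. Amer. Math. Soc.} \textbf{43} (1937), 133--142.

\bibitem{glt}
Y.~Gutman, E.~Lindenstrauss, and M.~Tsukamoto, `Mean dimension of
$\mathbb Z^k$-actions', \emph{Geom. Funct. Anal.} \textbf{26} (2016),
778--817.

\bibitem{kv}
R.~Kenyon and A.~Vershik, `Arithmetic construction of sofic
partitions of hyperbolic toral automorphisms', \emph{Ergodic Theory
Dynam. Systems} \textbf{18} (1998), 357--372.

\bibitem{lind}
D.~Lind, `A zeta function for $\mathbb Z^d$-actions', in
\emph{Ergodic theory of $\mathbb Z^d$ actions}, London Math. Soc.
Lecture Note Ser. \textbf{228}, pp.~433--450 (Cambridge Univ. Press,
Cambridge, 1996).

\bibitem{lsw}
D.~Lind, K.~Schmidt, and T.~Ward, `Mahler measure and entropy for
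commuting automorphisms of compact groups', \emph{Invent. Math.}
\textbf{101} (1990), 593--629.

\bibitem{lindenstrauss}
E.~Lindenstrauss, `Lowering topological entropy', \emph{J. Anal.
Math.} \textbf{67} (1995), 231--267.

\bibitem{mane}
R.~Ma\~n\'e, `Expansive homeomorphisms and topological dimension',
\emph{Trans. Amer. Math. Soc.} \textbf{252} (1979), 313--319.

\bibitem{manning}
A.~Manning, `Axiom~A diffeomorphisms have rational zeta functions',
\emph{Bull. London Math. Soc.} \textbf{3} (1971), 215--220.

\bibitem{mt}
T.~Meyerovitch and M.~Tsukamoto, `Expansive multiparameter actions
and mean dimension', \emph{Trans. Amer. Math. Soc.} \textbf{371}
(2019), 7275--7299.

\bibitem{ostrand}
P.~A. Ostrand, `Dimension of metric spaces and Hilbert's problem 13',
\emph{Bull. Amer. Math. Soc.} \textbf{71} (1965), 619--622.

\bibitem{schmidt90}
K.~Schmidt, `Automorphisms of compact abelian groups and affine
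varieties', \emph{Proc. London Math. Soc. (3)} \textbf{61} (1990),
480--496.

\bibitem{schmidt}
K.~Schmidt, \emph{Dynamical systems of algebraic origin}, Progress in
Mathematics \textbf{128} (Birkh\"auser, Basel, 1995).

\bibitem{sv}
K.~Schmidt and E.~Verbitskiy, `Abelian sandpiles and the harmonic
model', \emph{Comm. Math. Phys.} \textbf{292} (2009), 721--759.

\bibitem{sinai}
Ya.~G. Sinai, `Markov partitions and C-diffeomorphisms', \emph{Funct.
Anal. Appl.} \textbf{2} (1968), 61--82.

\end{thebibliography}

\end{document}
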